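# Density of arithmetic local systems and the decomposition theorem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong density conjecture of Esnault and Kerz: arithmetic local systems are Zariski dense in every Frobenius-stable closed subset of the deformation space of a variety over $\overline{\mathbb F}_p$. We deduce the decomposition and hard Lefschetz theorems for all semisimple $\ell$-adic perverse sheaves in characteristic $p$. We also prove de Jong's conjecture on arithmetic fundamental groups for every $\ell\ne p$, including $\ell=2$.

## 1. Introduction

Fix distinct primes $p$ and $\ell$. A variety is a separated scheme of finite type over a field, and a local system is a lisse $\overline{\mathbb Q}_\ell$-sheaf. Dropping a subscript $0$ denotes base change from $\mathbb F_q$ to $\overline{\mathbb F}_p$. Functors on complexes are derived.

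Abe [A1] showed that Deligne's *petits camarades* conjecture for curves is equivalent to a Langlands correspondence for isocrystals, and derived purity statements from it. On smooth varieties this programme is now complete: an irreducible coefficient object with finite determinant is pure and has companions at all primes [La, D2, Dr2, A2, AE, K2].

These results require a Frobenius structure, which most local systems over $\overline{\mathbb F}_p$ lack. We show that the local systems which have one control all the others.

Let $X_0/\mathbb F_q$ be normal and geometrically connected. Let $\bar\rho$ be a continuous semisimple representation of $\pi_1(X)$ over a finite field of characteristic $\ell$. Let $S_{\bar\rho}$ be the set of isomorphism classes of semisimple local systems on $X$ with semisimplified reduction $\bar\rho$. It carries a Noetherian Zariski topology, recalled in §4. After enlarging $q$, Frobenius acts on it by a homeomorphism $\varphi$. A point is *arithmetic* if it is fixed by a positive power of $\varphi$.

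**Theorem A.** *Let $Z\subset S_{\bar\rho}$ be closed and stable under a positive power of $\varphi$. Then the arithmetic points of $Z$ are dense in $Z$.*

For smooth $X$, this is the Strong Conjecture of Esnault and Kerz [EK2].

**Theorem B.** *Let $k$ be an algebraically closed field of characteristic $p$. Let $f:X\to Y$ be a morphism of $k$-varieties, and let $P$ be any semisimple perverse $\overline{\mathbb Q}_\ell$-sheaf on $X$.*

1. *If $f$ is proper, then $f_*P\cong\bigoplus_i{}^pH^i(f_*P)[-i]$, and every ${}^pH^i(f_*P)$ is semisimple.*
2. *If $f$ is projective and $\eta$ is the class of a relatively ample line bundle, then $\eta^i:{}^pH^{-i}(f_*P)\to{}^pH^i(f_*P)(i)$ is an isomorphism for all $i\ge0$.*
3. *If $X$ and $Y$ are normal, then $f^*$ takes semisimple local systems to semisimple local systems.*

In particular, hard Lefschetz holds for every semisimple local system on a smooth projective variety in characteristic $p$.

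**Theorem C** (de Jong's conjecture [dJ]). *Let $X_0/\mathbb F_q$ be normal and geometrically connected, and let $K$ be a local field of characteristic $\ell$. Every continuous representation $\pi_1(X_0)\to\mathrm{GL}_n(K)$ has finite image on $\pi_1(X)$.*

We also obtain numerical companions for local systems without Frobenius structure.

**Corollary D.** *Let $L$ be an irreducible local system on a smooth connected projective variety $X/\overline{\mathbb F}_p$. For every prime $\ell'\neq p$ there is an irreducible $\overline{\mathbb Q}_{\ell'}$-local system on $X$ with the same rank and Betti numbers as $L$. There is also an irreducible overconvergent $F$-isocrystal, on a model of $X$ over a finite field, with this rank and these Betti numbers.*

### Previous results

* **Density.** Esnault and Kerz proved Theorem A in rank one for smooth proper varieties and tori [EK1], and in tame rank two on $\mathbb P^1\setminus\{0,1,\infty\}$ [EK2]. They also proved it for $Z=S_{\bar\rho}$ when $X$ is a curve, $\bar\rho$ is absolutely irreducible and $\ell>2$. They observed that the general case implies hard Lefschetz [EK2].
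* **Decomposition and hard Lefschetz.** In characteristic $p$ these were known for sheaves of geometric origin [BBD] and, through [La], for arithmetic sheaves; see Zurbuchen [Z] for recent general versions. Hard Lefschetz was also known for rank one twists of arithmetic sheaves [EK1]. Over $\mathbb C$, the statements for all semisimple perverse sheaves were conjectured by Kashiwara. They were proved analytically by Sabbah and Mochizuki, and arithmetically by Drinfeld [Dr1] together with [BK, G2].
* **De Jong's conjecture.** It was known for $n\le2$ [dJ], under conditions on the residual representation [BK], and for $\ell\ne2$ by Gaitsgory [G2]. Gaitsgory gives the argument for $\ell>2n$ and sketches the extension to odd $\ell$.

### Method

Drinfeld's argument over $\mathbb C$ chooses $\ell$ so that the relevant locus of local systems has a smooth point modulo $\ell$. In characteristic $p$ the prime $\ell$ is imposed, and the locus may be arbitrarily singular. Our first new ingredient, Theorem 2.1, produces dense periodic points with no hypothesis on singularities.

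The second is a specialization argument for Frobenius traces. It deduces Theorem C from the geometric Langlands theorem for $\mathrm{GL}_n$ with $\overline{\mathbb Q}_\ell$-coefficients. For odd $\ell$, the reader may use [G2] in place of everything in §3 after Lemma 3.1.

Throughout, $\mathcal O$ is the ring of integers of a finite extension $E/\mathbb Q_\ell$, with uniformizer $\varpi$ and residue field $\mathbb F$.

## 2. Periodic points of automorphisms of local rings

For an automorphism $\varphi$ of a ring, let $I_n$ be the ideal generated by all elements $\varphi^n(a)-a$.

**Theorem 2.1.** *Let $(A,\mathfrak m)$ be a complete Noetherian local $\mathcal O$-algebra with finite residue field, and assume $A$ is an $\mathcal O$-flat domain. Let $\varphi$ be an $\mathcal O$-automorphism such that $A/(I_n,\varpi)$ is finite for all $n\ge1$. Then the map*
$$A\longrightarrow\prod_{n\ge1}(A/I_n)[1/\ell]$$
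*is injective.*

Write $\dim A=d+1$. Extend $\varpi$ to a system of parameters $\varpi,x_1,\dots,x_d$. Then $A$ is finite over its subring $\Lambda=\mathcal O[[x_1,\dots,x_d]]$.

We need a standard uniform annihilation lemma, going back to Roberts and Schenzel; see [BH, §8.1].

**Lemma 2.2.** *There is a nonzero $c\in A$ such that, for every system of parameters $z_1,\dots,z_{d+1}$,*
$$c\cdot\big((z_1,\dots,z_d):z_{d+1}\big)\subset(z_1,\dots,z_d).$$

*Proof.* For $b\le d$, the module $H^b_{\mathfrak m}(A)$ is Matlis dual to the finite torsion $\Lambda$-module $\mathrm{Ext}^{d+1-b}_\Lambda(A,\Lambda)$. Choose $0\ne c_0\in\Lambda$ killing all these modules.

The Koszul complex of $z$ has finite length homology. Hence there is a spectral sequence
$$H_a(z;H^b_{\mathfrak m}(A))\Rightarrow H_{a-b}(z;A).$$
Since $a\le d+1$, only terms with $b\le d$ contribute to $H_1(z;A)$. So $c=c_0^{d+1}$ kills $H_1(z;A)$. This module surjects onto the kernel of $z_{d+1}$ on $A/(z_1,\dots,z_d)$. ∎

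*Proof of Theorem 2.1.* Let $y_1,\dots,y_e$ generate $A$ over $\Lambda$, with minimal polynomials $P_j\in\Lambda[Y]$. As $A$ has characteristic zero,
$$\delta=\prod_jP_j'(y_j)\ne0.$$
Let $f$ lie in the kernel. We show that $c\,\delta^ef\in\mathfrak m^N$ for every $N\geq1$, which forces $f=0$.

The ring $A/\mathfrak m^N$ is finite, so we can choose $n$ with $I:=I_n\subset\mathfrak m^N$. Put
$$u_i=\varphi^n(x_i)-x_i,\qquad v_j=\varphi^n(y_j)-y_j.$$
These elements generate $I$, and $\varphi^n(\lambda)\equiv\lambda \bmod (u_1,\dots,u_d)$ for all $\lambda\in\Lambda$. Apply $\varphi^n$ to the equation $P_j(y_j)=0$. Taylor's formula gives $P_j'(y_j)v_j\in(u_1,\dots,u_d)+I^2$. Therefore
$$\delta I\subset(u_1,\dots,u_d)+\mathfrak m^NI.\tag{1}$$

Next we choose $g_i\in u_i+\mathfrak m^NI$ such that $g_1,\dots,g_d,\varpi$ is a system of parameters. Suppose $g_1,\dots,g_{i-1}$ have been chosen, with $i\le d$. The minimal primes over $(\varpi,g_1,\dots,g_{i-1})$ are not maximal. The ideal $(I,\varpi)$ is $\mathfrak m$-primary, so none of these primes contains $\mathfrak m^NI$. By prime avoidance for cosets, some $g_i\in u_i+\mathfrak m^NI$ lies in none of them. This completes the induction.

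Put $\mathfrak g=(g_1,\dots,g_d)\subset I$. By Nakayama's lemma, $I/\mathfrak g$ is generated by $v_1,\dots,v_e$. By (1), $\delta(I/\mathfrak g)\subset\mathfrak m^N(I/\mathfrak g)$. The determinant trick gives an element $\delta'$ with
$$\delta'\equiv\delta^e \bmod \mathfrak m^N,\qquad \delta'I\subset\mathfrak g.$$

By assumption $\varpi^af\in I$ for some $a\geq1$, so $\varpi^a\delta'f\in\mathfrak g$. Lemma 2.2, applied to $g_1,\dots,g_d,\varpi^a$, gives $c\,\delta'f\in\mathfrak g\subset\mathfrak m^N$. Hence $c\,\delta^ef\in\mathfrak m^N$. ∎

## 3. De Jong's conjecture

After enlarging $q$, we always take a smooth rational base point. Then $\pi_1(X_0)=\pi_1(X)\rtimes F^{\widehat{\mathbb Z}}$, where $F$ is the geometric Frobenius.

**Lemma 3.1.** *Let $\sigma$ be a continuous absolutely irreducible representation of $\pi_1(X)$ over a nonarchimedean local field, isomorphic to its conjugate by $F$. After a finite extension of coefficients, it extends continuously to $\pi_1(X_0)$ with $\det\sigma(F)=1$.*

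*Proof.* Choose an intertwiner $b$ of determinant one. Conjugation by $b$ preserves the lattice spanned by the image of $\sigma$ in the matrix algebra. So $b$ lies in a compact subgroup, and $F\mapsto b$ extends continuously to $F^{\widehat{\mathbb Z}}$. ∎

**Proposition 3.2.** *Let $C_0/\mathbb F_q$ be a smooth projective geometrically connected curve of genus $g\ge2$, and put $K=\mathbb F((t))$. Let $\rho:\pi_1(C_0)\to\mathrm{GL}_n(\mathbb F[[t]])$ be continuous. Suppose that $\rho|_{\pi_1(C)}$ has pro-$\ell$ image and is absolutely irreducible over $K$. Then, after enlarging $\mathbb F$, there is a nonzero unramified $K$-valued cusp form on $\mathrm{GL}_n$ with Hecke eigenvalues $q_v^{-i(i-1)/2}\operatorname{tr}\wedge^i\rho(F_v)$.*

### 3.1. Proposition 3.2 implies Theorem C

These reductions follow de Jong [dJ]. We may pass to dense open subsets, finite étale covers, and finite extensions of $\mathbb F_q$ and $K$. So assume $X$ is smooth and affine and the image is pro-$\ell$.

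The geometric image is topologically finitely generated, because $H^1(X,\mathbb F_\ell)$ is finite. By Bertini's theorem, the fundamental group of some smooth curve in $X$ surjects onto its Frattini quotient, hence onto the whole geometric image. So we may assume $X$ is a curve.

Inertia at a puncture acts through $\mathbb Z_\ell(1)$. A generator is conjugate to its $q$-th power, so it acts quasi-unipotently. In characteristic $\ell$ this means it has finite order. After passing to the cover defined by a deep congruence subgroup, the representation therefore extends to a smooth projective curve $C_0$.

A topologically finitely generated compact unipotent group in characteristic $\ell$ is nilpotent of finite exponent, hence finite. It thus suffices to treat each absolutely irreducible constituent $\rho$ of the geometric representation. After enlarging $q$, extend $\rho$ by Lemma 3.1. Class field theory settles rank one and shows that $\det\rho$ has finite order. In rank $n\ge2$ the group $\pi_1(C)$ is nonabelian, so $g\ge2$ and Proposition 3.2 applies.

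By Harder's theorem on the support of cusp forms, the unramified cusp forms with a given finite order central character form a finite-dimensional space. This space and its Hecke operators are defined over a finite field; see [dJ, §4]. So every $\operatorname{tr}\rho(F_v)$ is algebraic over $\mathbb F$, and therefore lies in $\mathbb F$. By Chebotarev, all traces of $\rho$ lie in $\mathbb F$.

Choose $h_1,\dots,h_{n^2}$ whose images form a basis of the matrix algebra. Any $\rho(h)$ is determined by the traces $\operatorname{tr}\rho(hh_i)\in\mathbb F$, so the image is finite. ∎

The rest of this section proves Proposition 3.2. Enlarging $\mathbb F$, we choose $\mathcal O$ with residue field $\mathbb F$ and containing $q^{1/2}$ and the $p$-th roots of unity.

### 3.2. Input with characteristic zero coefficients

Take a variable matrix $\gamma_v\in\mathrm{GL}_n$ for each closed point $v$ of $C_0$. Let $\mathcal H$ be the ring of regular functions over $\mathcal O$ in finitely many of these matrices.

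The Whittaker expansion of Shalika and Piatetski-Shapiro [FGKV, §2] defines an $\mathcal H$-valued function $f'(M,s)$. Here $M$ is a rank $n$ bundle on $C_0$, and $s$ is a nonzero rational map $\Omega^{\otimes(n-1)}\to M$. This function is cuspidal, has normalized Whittaker coefficient $1$, and has Hecke eigenvalues $q_v^{-i(i-1)/2}\operatorname{tr}\wedge^i\gamma_v$.

These properties are finite identities with coefficients in $\mathcal H$, since the integrals involved are averages with $p$-power denominators. They therefore survive the specialization $\gamma_v\mapsto\rho(F_v)$. It remains to prove that **the specialized function $f'_\rho(M,s)$ does not depend on $s$.**

Let $\mathrm{Bun}'_n$ be the stack of pairs $(M,s)$ with $s$ regular. To a rank $n$ local system $V$ on $C$, Laumon's construction attaches a complex $\mathcal S'_V$ on $\mathrm{Bun}'_n$ [FGV, §3.1]. We recall how it depends on $V$.

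Fix $d=\deg M-n(n-1)(g-1)\geq 0$. Up to a shift and twist,
$$\mathcal S'_V=\nu_!(\alpha^*\mathcal L_V\otimes\mathcal I).$$
Here $\nu:\widetilde{\mathcal Q}\to\mathrm{Bun}'_n$ is representable, $\mathcal I$ is an Artin–Schreier sheaf, and $\alpha$ maps $\widetilde{\mathcal Q}$ to the stack $\mathrm{Coh}^d_0$ of torsion sheaves of length $d$. None of these depends on $V$.

Laumon's sheaf is
$$\mathcal L_V=\big(\mathrm{pr}_{1*}(\mathrm{Spr}\otimes V^{\boxtimes d})\big)^{S_d}.$$
Here $\mathrm{Spr}$, on $\mathrm{Coh}_0^d\times_{C^{(d)}}C^d$, is the direct image of the constant sheaf from the stack of torsion sheaves with a complete flag. It is $S_d$-equivariant by smallness [Lau].

Given an $\mathbb F_q$-variety $T_0\to\mathrm{Bun}'_n$, push $\mathrm{Spr}\otimes\mathcal I$ forward with compact supports from $\widetilde{\mathcal Q}_{T_0}\times_{C_0^{(d)}}C_0^d$ to $C_0^d\times T_0$. This gives an $S_d$-equivariant constructible $E$-complex $\mathcal N_T$, whose formation commutes with base change in $T$. By the projection formula, up to the same shift and twist,
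$$\mathcal S'_V|_T=\big(\mathrm{pr}_{T*}(V^{\boxtimes d}\otimes\mathcal N_T)\big)^{S_d}.\tag{2}$$

For any $S_d$-equivariant constructible $E$-complex $\mathcal N$ on $C_0^d$, define
$$P_{\mathcal N}(\gamma)=\sum_{D\in C_0^{(d)}(\mathbb F_q)}\operatorname{tr}\Big(F,\Big(\bigoplus_{c\mapsto D}V_{c_1}\otimes\cdots\otimes V_{c_d}\otimes\mathcal N_c\Big)^{S_d}\Big).\tag{3}$$
The inner sum runs over the geometric points $c$ of $C^d$ above $D$. In each term, $V$ denotes the rank $n$ Weil sheaf on the finite scheme $\operatorname{supp}D$ with Frobenius matrices $\gamma_v$.

We have $P_{\mathcal N}\in\mathcal H$. To see this, take $V_{c_i}=\mathcal O^n$ and choose stable lattices in the cohomology of the stalks $\mathcal N_c$. The invariants are then $\mathcal O$-lattices, on which Frobenius acts by matrices with entries in $\mathcal H$.

We use two known theorems.

**(G1)** ([FGV, §§3 and 6], with the vanishing theorem of [G1].) There is an open substack of $\mathrm{Bun}_n$ over which $\mathcal S'_V$ descends to $\mathrm{Bun}_n$ for every irreducible rank $n$ local system $V$ on $C$. It contains every sufficiently positive twist of any given bundle. No Frobenius structure on $V$ is required.

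**(G2)** ([FGKV, §§3–5].) For $x=(M,s)\in\mathrm{Bun}'_n(\mathbb F_q)$, one has $P_{\mathcal N_x}=\epsilon_d\,f'(M,s)$ in $\mathcal H$. Here $\epsilon_d$ is a sign times a power of $q^{1/2}$, depending only on $d,n,g$.

In [FGKV], (G2) is stated for the Frobenius classes of a local system. Its proof is local and applies to arbitrary $\gamma$. It writes the left side as a finite sum of Artin–Schreier values times traces on stalks of Laumon's sheaf, computes these from the $\gamma_v$ alone, and applies the Casselman–Shalika formula.

### 3.3. Lifting the geometric representation

The maximal pro-$\ell$ quotient $\Pi$ of $\pi_1(C)$ is the pro-$\ell$ completion of the surface group $\Gamma_g$. The $\mathcal O$-scheme $H=\mathrm{Hom}(\Gamma_g,\mathrm{GL}_n)$ is the fibre over $1$ of the product of commutators $\mu:\mathrm{GL}_n^{2g}\to\mathrm{SL}_n$.

At the $K$-point $\rho$, the cokernel of $d\mu$ in $\mathfrak{gl}_n$ is $H^2(\Gamma_g,\operatorname{ad}\rho)$. This is one-dimensional by Poincaré duality and Schur's lemma. So $d\mu$ surjects onto $\mathfrak{sl}_n$, and $H$ is smooth over $\mathcal O$ at $\rho$.

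Let $A$ be the completed local ring of $H\times\mathbb A^1_t$ at $(\rho\bmod t,\,0)$. It represents lifts of $(\rho\bmod t)|_\Pi$ to complete local $\mathcal O[[t]]$-algebras. Let $r$ be the universal lift, and let $\mathfrak p$ be the kernel of the surjection $A\to\mathbb F[[t]]$ defined by $\rho$.

Put $B=A_{\mathfrak p}$, whose residue field is $K$. The completion map of an excellent local ring is regular. Hence $B$ is $\mathcal O$-flat, and both $B$ and $B/\varpi$ are regular.

Choose a lift $b\in\mathrm{GL}_n(\mathcal O[[t]])$ of $\rho(F)$. The universal property gives an $\mathcal O[[t]]$-automorphism $\varphi$ of $A$ with
$$\varphi(r(h))=b^{-1}r(FhF^{-1})\,b.$$
It preserves $\mathfrak p$ and acts trivially on $A/\mathfrak p$. We replace $A$ by its maximal $\mathcal O$-flat quotient, which does not change $B$.

The representation $r$ defines a lisse sheaf $\mathcal V$ of free $A$-modules on $C$. The operator $b\circ\varphi$ gives it a $\varphi$-*semilinear* Frobenius structure. Modulo $\mathfrak p$ we recover $\rho$ with its given Frobenius structure.

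For a constructible $E$-complex $\mathcal N$, define the cohomology of $\mathcal V^{\boxtimes d}\otimes\mathcal N$ as follows. Choose an $\mathcal O$-model of $\mathcal N$, take the derived limit over the finite rings $A/\mathfrak m^j$, and invert $\ell$. By the finiteness theorems of [SGA], the result is a perfect $A[1/\ell]$-complex, and its formation commutes with specialization $A\to\overline{\mathbb Q}_\ell$.

### 3.4. Specializing traces

For a finite $B$-module $N$ with a $\varphi$-semilinear automorphism $F$, put
$$\tau(N)=\sum_i(-1)^i\operatorname{tr}\big(F,\mathrm{Tor}_i^B(N,K)\big)\in K.$$
The sum is finite because $B$ is regular, and $\tau$ is additive in exact sequences.

**Lemma 3.3.** *The element $\tau(N)$ depends only on $N[1/\ell]$ with its operator $F$.*

*Proof.* By additivity it suffices to show that $\tau(N)=0$ when $\varpi N=0$. In that case $N\otimes^L_BB/\varpi$ has homology $N$ in degrees $0$ and $1$. The two Frobenius actions agree, because $\varphi(\varpi)=\varpi$. Since $B/\varpi$ is regular, each copy makes a finite contribution after tensoring with $K$, and the contributions cancel. ∎

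This is an analogue of Brauer's decomposition map. Thus $\tau$ is defined and additive on those $B[1/\ell]$-modules with Frobenius that admit a stable finite $B$-lattice. We apply it to $A[1/\ell]$-modules by localization, and to graded modules by taking alternating sums.

**Lemma 3.4.** *For $\mathcal N$ as in (3),*
$$\tau\big(H^*(C^d,\mathcal V^{\boxtimes d}\otimes\mathcal N)^{S_d}\big)=P_{\mathcal N}\big((\rho(F_v))_v\big).$$

*Proof.* Both sides are additive in $\mathcal N$. By truncation and stratification, we may assume that $\mathcal N$ is the extension by zero of an equivariant lisse sheaf on the preimage of a locally closed $\Sigma_0\subset C_0^{(d)}$. We may also assume that the divisors in $\Sigma_0$ have constant multiplicity type. The preimage is then finite étale over $\Sigma_0$ up to universal homeomorphism.

Choose an equivariant lattice $\mathcal N^\circ$ and put
$$\mathcal G=\big(\mathrm{sym}_*(\mathcal V^{\boxtimes d}\otimes_{\mathcal O}\mathcal N^\circ)\big)^{S_d}.$$
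Choose bases of $\mathcal V$ at the points of a divisor. Since $A$ is $\mathcal O$-flat, the stalk of $\mathcal G$ at that divisor is $A$ tensored with the $\mathcal O$-lattice of invariants described after (3). In particular, $\mathcal G$ is lisse on $\Sigma$ with finite free stalks.

After inverting $\ell$, the module $H_c^*(\Sigma,\mathcal G)$ is the cohomology in the statement. By Lemma 3.3 and the Tor spectral sequence, the left side therefore equals
$$\operatorname{tr}\big(F,R\Gamma_c(\Sigma,\mathcal G\otimes_A\mathbb F[[t]])\big).$$
Apply the trace formula over each ring $\mathbb F[t]/t^j$ [SGA, Rapport, 4.10]. It identifies this trace with the sum of the traces on the stalks at $D\in\Sigma_0(\mathbb F_q)$. These are the terms of (3), specialized at $\gamma_v=\rho(F_v)$. ∎

### 3.5. End of the proof of Proposition 3.2

We must show that $f'_\rho(M,s_0)=f'_\rho(M,s_1)$. By the central Hecke property we may twist $M$ by a large effective divisor. So assume that $s_0$ and $s_1$ are regular, that $M$ lies in the open substack of (G1), and that $\dim\mathrm{Hom}(\Omega^{\otimes(n-1)},M)\ge2$. Passing through a third section if necessary, we may assume $s_0$ and $s_1$ are linearly independent.

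The sections $(1-u)s_0+us_1$ define a map $T_0=\mathbb A^1\to\mathrm{Bun}'_n$ lying over $M$. For $x\in\{0,1\}$, consider the Frobenius-equivariant restriction map
$$R\Gamma(C^d\times T,\mathcal V^{\boxtimes d}\otimes\mathcal N_T)^{S_d}\longrightarrow R\Gamma(C^d,\mathcal V^{\boxtimes d}\otimes\mathcal N_x)^{S_d}.\tag{4}$$

Choose $h_1,\dots,h_{n^2}\in\Pi$ whose images under $\rho$ form a basis of the matrix algebra. Then $\Delta=\det(\operatorname{tr}r(h_ih_j))$ does not lie in $\mathfrak p$. Every closed point of $\operatorname{Spec}A[1/\ell\Delta]$ has residue field finite over $E$, and gives an irreducible local system $V$ on $C$.

By (2), the derived fibre of (4) at such a point is, up to shift and twist, the restriction map
$$R\Gamma(\mathbb A^1,\mathcal S'_V|_T)\to(\mathcal S'_V)_x.$$
By (G1), the complex $\mathcal S'_V|_T$ is constant, so this map is an isomorphism.

The cone of (4) is perfect, so it vanishes over $A[1/\ell\Delta]$, and hence over $B[1/\ell]$. Consequently $\tau$ takes the same value on the targets of (4) for $x=0$ and $x=1$. Lemma 3.4 and (G2) give $f'_\rho(M,s_0)=f'_\rho(M,s_1)$. This proves Proposition 3.2 and Theorem C. ∎

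## 4. Proof of Theorem A

Put $G=\pi_1(X)$, let $r$ now denote the rank of $\bar\rho$, and take $\bar\rho$ with coefficients in $\mathbb F$. Every open subgroup of $G$ has finite $H^1(-,\mathbb F_\ell)$. We use the following facts about Chenevier's determinants, also called pseudorepresentations.

* The universal deformation ring $R$ of the determinant of $\bar\rho$ is a complete Noetherian local $\mathcal O$-algebra. It is topologically generated by coefficients of characteristic polynomials, and its formation commutes with enlarging $\mathcal O$. One has $S_{\bar\rho}=\operatorname{Spm}(R\otimes_{\mathcal O}\overline{\mathbb Q}_\ell)$, which defines the Zariski topology [Ch; EK2, §4].
* The universal Cayley–Hamilton quotient $\mathcal E$ of $R[[G]]$ is a finite $R$-module spanned by $G$, and $G\to\mathcal E^\times$ is continuous for the adic topology [WE, Proposition 3.6].
* Over an algebraically closed field, a determinant comes from a unique semisimple representation. If that representation is irreducible, a Cayley–Hamilton algebra with this determinant is a matrix algebra [Ch, Theorems 2.12 and 2.22].

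The automorphism $h\mapsto FhF^{-1}$ of $G$ induces compatible automorphisms $\varphi$ of $R$ and $\mathcal E$.

We also use the following consequence of the Langlands correspondence.

**(Purity)** An irreducible arithmetic local system descends, after enlarging $q$, to a lisse sheaf on $X_0$ that is pure of weight zero.

Indeed, the extension in Lemma 3.1 has determinant of finite order [D1, 1.3.4]. It is therefore pure of weight zero by [La, VII.7] and [D2, 1.6].

**Proposition 4.1.** *For all $n\geq 1$, the ring $R/(I_n,\varpi)$ is finite.*

*Proof.* Suppose not. Normalizing a one-dimensional quotient domain gives a continuous map $x:R\to\mathbb F'[[t]]$ with infinite image and $x\varphi^n=x$, where $\mathbb F'$ is finite.

The associated semisimple representation of $G$ factors through $\mathcal E$. So it is continuous and defined over a finite extension of $\mathbb F'((t))$. By uniqueness, $\varphi^n$ permutes its absolutely irreducible constituents. By Lemma 3.1 and Theorem C, each constituent has finite image.

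The coefficients of all characteristic polynomials are therefore algebraic over $\mathbb F'$, so they lie in $\mathbb F'$. Hence $x(R)\subset\mathbb F'$, a contradiction. ∎

The next proposition extends a familiar weight argument at irreducible points (compare [Li, EK2]) to all semisimple points.

**Proposition 4.2.** *For all $n\geq 1$, the $E$-algebra $(R/I_n)[1/\ell]$ is finite and reduced.*

*Proof.* By Proposition 4.1 and completeness, $R/I_n$ is finite over $\mathcal O$. Let $x:R/I_n\to E'[\varepsilon]$ be an $\mathcal O$-algebra map, where $E'/E$ is finite and $\varepsilon^2=0$. We must show that $x$ takes values in $E'$. Write the associated trace as $T=T_0+\varepsilon T_1$. By Newton's identities, it suffices to prove that $T_1$ vanishes on $G$.

Let $\mathcal B$ be the $E'$-span of $G$ in $\mathcal E\otimes_{R,x}E'[\varepsilon]$. It is a finite-dimensional algebra on which $\varphi^n$ acts, preserving $T$. Let $J$ be its radical. After enlarging $E'$, write $\mathcal B/J=\prod_i\mathrm{End}(V_i)$.

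The $V_i$ are permuted by $\varphi^n$, so they are arithmetic. Enlarging $q$ and $E'$, we may assume that $n=1$ and that each $V_i$ is pure of weight zero on $X_0$. Then $\varphi$ acts on $\mathrm{End}(V_i)$ by conjugation by Frobenius.

Put $N=\mathrm{End}(\bigoplus_i V_i)$. It is pure of weight zero, and it contains every simple $\mathcal B/J$-bimodule. Let $W$ be the space of bimodule maps $J/J^2\to N$.

By the Wedderburn–Malcev theorem, each $w\in W$ extends to a derivation $\partial:\mathcal B\to N$, unique up to an inner derivation. Inner derivations vanish on $J$. Since $G$ spans $\mathcal B$, the continuous cocycle $h\mapsto\partial(h)h^{-1}$ is a coboundary only when $\partial$ is inner. We obtain Frobenius-equivariant injections
$$W\hookrightarrow H^1(G,N)\hookrightarrow H^1(X^{\mathrm{sm}},N).$$

The last group has weights $\ge1$ [D1, 3.3.5]. Evaluation embeds $J/J^2$ in $\mathrm{Hom}(W,N)$, so $J/J^2$ has weights $\le-1$. Each $J^a/J^{a+1}$ is a quotient of $(J/J^2)^{\otimes a}$, so $J$ has only negative weights. The invariant functional $T_1$ therefore vanishes on $J$.

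Since $T_1(ab)=T_1(ba)$, it follows that $T_1=\sum_ic_i\operatorname{tr}_{V_i}$. Lift a rank one idempotent of $\mathrm{End}(V_i)$ to an idempotent $e\in\mathcal B$. For a determinant over a local ring, the trace of an idempotent is an integer [Ch, §2]. Hence $c_i=T_1(e)=0$. ∎

*Proof of Theorem A.* Passing to irreducible components and enlarging $q$, assume $Z$ is irreducible and $\varphi$-stable. Let $f\in R\otimes\overline{\mathbb Q}_\ell$ vanish at the arithmetic points of $Z$. Enlarging $\mathcal O$ and rescaling, assume that $f\in R$ and that $Z$ is cut out by elements of $R$.

Let $A$ be the quotient of $R$ by the ideal of functions vanishing on $Z$. It is an $\mathcal O$-flat domain, and it satisfies the hypothesis of Theorem 2.1 by Proposition 4.1.

By Proposition 4.2, each $(A/I_nA)[1/\ell]$ is a finite product of fields. Its $\overline{\mathbb Q}_\ell$-points are arithmetic points of $Z$, so $f$ maps to zero in it. Theorem 2.1 gives $f=0$ in $A$. ∎

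## 5. Proof of Theorem B and Corollary D

The strategy of this section is that of Drinfeld [Dr1] and Esnault–Kerz [EK2]. Until §5.4 the ground field is $\overline{\mathbb F}_p$.

### 5.1. The Frobenius orbit of a local system

Let $L$ be an irreducible local system of rank $r$ on a normal connected variety $U$. Descend $U$, and any finite collection of varieties, morphisms and line bundles under discussion, to a large finite field.

Let $Z$ be an irreducible component of the closure of $\{\varphi^mL:m\in\mathbb Z\}$. It is stable under a power of $\varphi$, and the orbit points lying in $Z$ are dense in it. Let $A$ be its coordinate domain, as in §4, and write $L_z$ for the local system at $z\in Z$.

We say that a statement holds for *generic* $z$ if it holds outside the zero set of a nonzero element of $A$. For example, $L_z$ is irreducible for generic $z$, by the Gram determinant argument of §3.5.

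By Theorem A, every nonempty open subset of $Z$ contains both an orbit point and an arithmetic point. This gives the following principle.

**(★)** *If an invariant of local systems is preserved by $\varphi$ and is generically constant on $Z$, then its value at $L$ equals its value at some irreducible arithmetic local system of rank $r$.*

All invariants used below are preserved by $\varphi$, by transport of structure along the Frobenius automorphism of $\overline{\mathbb F}_p$. We must prove that they are generically constant.

### 5.2. Families

Choose $\Lambda=\mathcal O[[x_1,\dots,x_d]]\subset A$ with $A$ finite over $\Lambda$. For the regular ring $\Lambda$, the categories $D^b_c(-,\Lambda)$ have a standard t-structure and the six operations [Ek; GL, Appendix A]. Gluing as in [BBD, §§1.4 and 2.2] gives a perverse t-structure. Its heart is defined by the conditions
$$i_S^*\mathcal K\in D^{\le-\dim S},\qquad i_S^!\mathcal K\in D^{\ge-\dim S}\tag{5}$$
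on a sufficiently fine stratification by smooth connected strata $S$.

A *family* is an object $\mathcal K\in D^b_c(-,\Lambda)$ together with a $\Lambda$-algebra map $A\to\mathrm{End}(\mathcal K)$. Direct and inverse images and truncations take families to families, by functoriality.

For generic $z$, the algebra $A\otimes_{\Lambda,z}\overline{\mathbb Q}_\ell$ is a product of copies of $\overline{\mathbb Q}_\ell$, one of which corresponds to $z$. Let $\mathcal K_z$ be the corresponding summand of $\mathcal K\otimes^L_{\Lambda,z}\overline{\mathbb Q}_\ell$. This operation commutes with $f_*,f_!,f^*,f^!$, because every finite $\Lambda$-module has a finite free resolution.

Left multiplication by $\pi_1(U)$ on $\mathcal E\otimes_RA$ defines a lisse family $\mathcal M$ on $U$. For generic $z$, its fibre is a matrix algebra, so
$$\mathcal M_z\cong L_z^{\oplus r}.$$

**Lemma 5.1.** *Ordinary and perverse cohomology of a family commute with generic specialization. So do kernels, cokernels and images of morphisms of perverse families. Whether $\mathcal K_z$ vanishes is generically constant.*

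*Proof.* The stalks of the sheaves $H^i(\mathcal K)$ fall into finitely many isomorphism classes of finite $A$-modules. After inverting a nonzero element of $\Lambda$, they are free over $\Lambda$ and over $A$. This proves the assertions about ordinary cohomology and vanishing.

If $\mathcal K$ is perverse, choose a stratification on which all $i_S^*\mathcal K$ and $i_S^!\mathcal K$ have lisse cohomology. Apply the previous paragraph to these complexes. It shows that $\mathcal K_z$ satisfies (5) for generic $z$, so $\mathcal K_z$ is perverse.

For an arbitrary family, apply this to each of its finitely many perverse cohomology objects. Truncation triangles then specialize to truncation triangles. Likewise, short exact sequences of perverse families specialize to short exact sequences. ∎

**Lemma 5.2.** *For a lisse family or a perverse family $\mathcal K$, whether $\mathcal K_z$ is semisimple is generically constant.*

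*Proof.* A lisse family on a connected variety is a finite $A$-module $N$ with a group action. Let $\mathcal D\subset\mathrm{End}_A(N)$ be the span of the group. After inverting an element of $A$, the modules $N$, $\mathcal D$ and $\mathrm{End}(N)/\mathcal D$ are free. Then $\mathcal D_z$ is the span of the group in $\mathrm{End}(N_z)$.

In characteristic zero, $N_z$ is semisimple exactly when the form $\operatorname{tr}_{N_z}(ab)$ is nondegenerate on $\mathcal D_z$. This is the nonvanishing of a single discriminant, so it is generically constant.

For perverse sheaves we use a standard criterion; compare [dCM]. Let $P$ be perverse. Choose smooth connected strata, ordered so that each initial union is open, on which $i_S^*P$ and $i_S^!P$ have lisse cohomology. Then $P$ is semisimple if and only if, for every $S$, the natural map
$$H^{-\dim S}(i_S^!P)\longrightarrow H^{-\dim S}(i_S^*P)\tag{6}$$
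is an isomorphism of semisimple local systems.

To prove the criterion, argue by induction on the number of strata. Let $i$ be the inclusion of the last stratum, which is closed. If (6) is an isomorphism there, the composite
$$i_*\,{}^pH^0i^!P\to P\to i_*\,{}^pH^0i^*P$$
splits off a summand supported on that stratum. The complement has no subobject or quotient supported there, so it is an intermediate extension. This proves sufficiency. For necessity, note that a simple perverse sheaf is either supported on the stratum or killed by both ${}^pH^0i^!$ and ${}^pH^0i^*$.

Finally, choose such a stratification for the family $\mathcal K$. By Lemma 5.1 and the lisse case, each condition in the criterion is generically constant. ∎

### 5.3. Proofs over $\overline{\mathbb F}_p$

*Theorem B for projective $f$.* We may assume that $P=j_{!*}L[\dim U]$, where $j:U\to X$ is a locally closed immersion, $U$ is smooth and connected, and $L$ is irreducible.

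Put $\mathcal K=j_{!*}\mathcal M[\dim U]$ and $P_z=j_{!*}L_z[\dim U]$. Intermediate extension is the image of ${}^pH^0j_!\to{}^pH^0j_*$. Lemma 5.1 therefore gives, for generic $z$,
$$\big({}^pH^i(f_*\mathcal K)\big)_z\cong{}^pH^i(f_*P_z)^{\oplus r},$$
compatibly with $\eta$.

By Lemma 5.2, semisimplicity of these sheaves is generically constant. By Lemma 5.1, applied to the kernel and cokernel of $\eta^i$, so is the hard Lefschetz property.

By (★) we may now assume $L$ is arithmetic. By (Purity) and [BBD, 5.3.2], $P$ descends to a pure perverse sheaf over a finite field. Both properties then hold by [BBD, 5.1.14, 5.3.8, 5.4.4 and 5.4.10]. The splitting of $f_*P$ follows from relative hard Lefschetz by Deligne's criterion [D0].

*Theorem B(3).* We may assume $X$ and $Y$ are connected and $L$ is irreducible on $U=Y$. Apply Lemma 5.2 to $f^*\mathcal M$, and then apply (★). We may thus assume that $L$ descends to a pure sheaf. Then so does $f^*L$, which is therefore semisimple by [D1, 3.4.1(iii)].

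*Corollary D.* Apply Lemma 5.1 to $R\Gamma(X,\mathcal M)$. It shows that the Betti numbers of $L_z$ are generically constant. By (★) we may assume that $L$ descends to a pure sheaf with determinant of finite order.

This sheaf has irreducible $\ell'$-adic companions [La, D2, Dr2] and an irreducible crystalline companion [A2, K2]. Their cohomology in degree $i$ is pure of weight $i$ [D1, K1]. Their common $L$-function therefore determines their Betti numbers.

The same argument, applied to endomorphism sheaves, shows that each $\ell'$-adic companion has only scalar geometric endomorphisms. It is geometrically semisimple by purity, hence geometrically irreducible. ∎

### 5.4. Arbitrary ground fields and proper morphisms

Let $k$ be any algebraically closed field of characteristic $p$. We use the specialization procedure of [BBD, 6.1.8–6.1.10]. It is written there for $\mathbb C$, but uses only spreading out and Deligne's generic base change theorem. It applies to all constructible complexes, because only their reductions modulo $\ell$ are spread out.

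By restriction of scalars and passage to summands, it suffices to treat $\mathbb Q_\ell$-coefficients. Choose a $\mathbb Z_\ell$-model of $P$. On $X$ and $Y$, choose smooth stratifications $\mathcal T$ and finite sets $\mathcal L$ of irreducible lisse $\mathbb F_\ell$-sheaves on the strata.

Let $D_{\mathcal T,\mathcal L}$ consist of the complexes whose reductions modulo $\ell$ have cohomology that is lisse on the strata, with constituents in $\mathcal L$. After refining the data, these categories contain $P$ and are respected by $f_*$ and by direct images from strata [BBD, 2.2.10].

Spread this finite collection of data over an integral $\overline{\mathbb F}_p$-variety whose function field lies in $k$. Shrink the base so that the relevant direct images and relative Ext sheaves commute with base change, and the latter are lisse. For a closed point $s$, restriction from the strict henselization at $s$ gives equivalences [BBD, 6.1.9]
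$$D_{\mathcal T,\mathcal L}(X,\mathbb Z_\ell)\simeq D_{\mathcal T,\mathcal L}(X_s,\mathbb Z_\ell),$$
and likewise for $Y$. They are t-exact for both t-structures and commute with $f_*$ and $\eta$.

After inverting $\ell$, the simple objects of the perverse heart on either side are intermediate extensions of irreducible lisse sheaves on strata. They are therefore simple among all perverse sheaves. So the equivalences preserve and reflect semisimplicity. Together with Deligne's criterion, this transfers the projective case from $\overline{\mathbb F}_p$ to $k$.

The same procedure, with $f^*$ in place of $f_*$, transfers (3). Here one shrinks the base so that the fibres are normal, and tests semisimplicity of a local system on the open strata.

Finally, let $f$ be proper and $P$ simple. Replace $X$ by the support of $P$. Chow's lemma gives a projective birational map $h:X'\to X$ such that $fh$ is projective. Let $P'$ be the simple perverse sheaf on $X'$ that agrees generically with $P$.

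By the projective case for $h$, the sheaf $P$ is a direct summand of $h_*P'$. Hence $f_*P$ is a direct summand of $(fh)_*P'$. By the projective case for $fh$, the latter is a direct sum of shifted simple perverse sheaves. By Krull–Schmidt, so is $f_*P$. This completes the proof of Theorem B. ∎

## References

[A1] T. Abe, *Langlands program for p-adic coefficients and the petites camarades conjecture*, arXiv preprint, 2011.

[A2] T. Abe, *Langlands correspondence for isocrystals and the existence of crystalline companions for curves*, J. Amer. Math. Soc. 31 (2018).

[AE] T. Abe, H. Esnault, *A Lefschetz theorem for overconvergent isocrystals with Frobenius structure*, Ann. Sci. ÉNS 52 (2019).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press.

[BK] G. Böckle, C. Khare, *Mod ℓ representations of arithmetic fundamental groups II*, Compos. Math. 142 (2006).

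[Ch] G. Chenevier, *The p-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, arXiv:0809.0415.

[dCM] M. de Cataldo, L. Migliorini, *The Hodge theory of algebraic maps*, Ann. Sci. ÉNS 38 (2005).

[dJ] A. J. de Jong, *A conjecture on arithmetic fundamental groups*, Israel J. Math. 121 (2001).

[D0] P. Deligne, *Décompositions dans la catégorie dérivée*, Proc. Sympos. Pure Math. 55, Part 1 (1994).

[D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[D2] P. Deligne, *Finitude de l'extension de ℚ engendrée par des traces de Frobenius, en caractéristique finie*, Mosc. Math. J. 12 (2012).

[Dr1] V. Drinfeld, *On a conjecture of Kashiwara*, Math. Res. Lett. 8 (2001).

[Dr2] V. Drinfeld, *On a conjecture of Deligne*, Mosc. Math. J. 12 (2012).

[Ek] T. Ekedahl, *On the adic formalism*, The Grothendieck Festschrift II (1990).

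[EK1] H. Esnault, M. Kerz, *Étale cohomology of rank one ℓ-adic local systems in positive characteristic*, Selecta Math. 27 (2021).

[EK2] H. Esnault, M. Kerz, *Density of arithmetic representations of function fields*, Épijournal Géom. Algébrique 6 (2022).

[FGKV] E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, *Geometric realization of Whittaker functions and the Langlands conjecture*, J. Amer. Math. Soc. 11 (1998).

[FGV] E. Frenkel, D. Gaitsgory, K. Vilonen, *On the geometric Langlands conjecture*, J. Amer. Math. Soc. 15 (2002).

[G1] D. Gaitsgory, *On a vanishing conjecture appearing in the geometric Langlands correspondence*, Ann. of Math. 160 (2004).

[G2] D. Gaitsgory, *On de Jong's conjecture*, Israel J. Math. 157 (2007).

[GL] O. Gabber, F. Loeser, *Faisceaux pervers ℓ-adiques sur un tore*, Duke Math. J. 83 (1996).

[K1] K. Kedlaya, *Fourier transforms and p-adic "Weil II"*, Compos. Math. 142 (2006).

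[K2] K. Kedlaya, *Étale and crystalline companions I, II*, arXiv:1811.00204 and arXiv:2008.13053.

[La] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[Lau] G. Laumon, *Correspondance de Langlands géométrique pour les corps de fonctions*, Duke Math. J. 54 (1987).

[Li] D. Litt, *Arithmetic representations of fundamental groups II: finiteness*, Duke Math. J. 170 (2021).

[SGA] P. Deligne et al., *Cohomologie étale (SGA 4½)*, Lecture Notes in Math. 569.

[WE] C. Wang-Erickson, *Algebraic families of Galois representations and moduli spaces*, Math. Ann. 371 (2018).

[Z] B. Zurbuchen, *Spreading out perverse sheaves*, arXiv:2610.06707.
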